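\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\del}{\partial}
\newcommand{\boldhead}[1]{\subsection*{#1}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{Exotic actions of diffeomorphism groups of circles and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

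\begin{document}
\maketitle

\begin{abstract}
We study which closed manifolds admit a smooth action of the diffeomorphism group of a sphere. We prove that the universal cover of $\Diff_0(S^1)$ acts smoothly and faithfully on \emph{every} closed orientable manifold of odd dimension at least three. We also prove that every free circle action on a closed manifold extends to a smooth action of $\Diff_0(S^1)$, and that some finite cover of $\Diff_0(S^1)$ acts nontrivially on a closed connected manifold if and only if the manifold has a circle action without fixed points.

Spheres of higher odd dimension are rigid. For $n$ odd, there is a nontrivial homomorphism $\Diff_0(S^n)\to\Diff(S^m)$ if and only if $m=n$, or $n=1$ and $m$ is odd.
\end{abstract}

\section{Introduction}

For a closed manifold $M$, write $\Diff(M)$ for its group of $C^\infty$ diffeomorphisms and $\Diff_0(M)$ for the identity component. There are some evident ways to make $\Diff_0(M)$ act on another manifold $N$. One can take $N$ to be a product with $M$, a bundle of tangent flags, a compactified configuration space, or a suitable cover of one of these. In each case $N$ is visibly built from $M$. A program that goes back to Ghys \cite{Gh} asks how much of the topology of $N$ is forced by the existence of a nontrivial homomorphism
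$$\Diff_0(M)\to\Diff(N).$$
Ghys, Herman and Mann found the first restrictions. In particular, the diffeomorphism group of an odd-dimensional sphere has no nontrivial differentiable action on any ball \cite{Mann}. Their arguments rest on rotations, and this suggests three questions.
\begin{enumerate}[i)]
\item \textbf{Extension}: If the rotations of $S^1$ act on $N$ without fixed points, does the action extend to all of $\Diff_0(S^1)$?
\item \textbf{Torsion}: Which restrictions on $N$ remain if $\Diff_0(S^1)$ is replaced by its universal cover, which has no nontrivial compact subgroup?
\item \textbf{Spheres}: On which spheres does $\Diff_0(S^n)$ act?
\end{enumerate}

We use the following notation. The circle is $S^1=\R/\Z$, and $G=\Diff_0(S^1)$. Its universal cover $\tG$ is the group of diffeomorphisms $g$ of $\R$ with $g(x+1)=g(x)+1$. The $k$-fold cover $G^{(k)}$ is the quotient of $\tG$ by the translation $x\mapsto x+k$, and its rotation subgroup is $\R/k\Z$. An \emph{action} of a topological group on $N$ always means a continuous homomorphism to $\Diff(N)$. For the groups $\Diff_0(M)$, continuity is automatic \cite{Hu}.

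\boldhead{Summary of results}

\noindent\textbf{Actions on arbitrary manifolds.} For orientable manifolds of odd dimension, the answer to the second question is that no restriction remains.

\begin{theorem}\label{odd thm}
The group $\tG$ acts faithfully, and without global fixed points, on every closed orientable manifold of odd dimension at least $3$.
\end{theorem}

For instance, it acts on hyperbolic homology $3$-spheres and on all odd-dimensional exotic spheres. The parity hypothesis cannot be dropped: a connected closed manifold with a nontrivial action of $\tG$ has Euler characteristic zero (Proposition \ref{no zero prop}).

\medskip
\noindent\textbf{Extending circle actions.} For the finite covers of $G$, taken together, we obtain a necessary and sufficient condition.

\begin{theorem}\label{circle thm}
Let $N$ be a closed connected manifold and let $k,r\geq1$.
\begin{enumerate}[a)]
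\item Every smooth action of the torus $(\R/k\Z)^r$ on $N$ whose stabilizers have order dividing $k$ extends to an action of $(G^{(k)})^r$. In particular, every free circle action on $N$ extends to an action of $\Diff_0(S^1)$.
\item Conversely, if $(G^{(k)})^r$ acts on $N$ and each factor acts nontrivially, then the torus $(\R/k\Z)^r$ acts with finite stabilizers.
\end{enumerate}
Thus some finite cover of $\Diff_0(S^1)$ acts nontrivially on $N$ if and only if $N$ has a smooth circle action without fixed points.
\end{theorem}

Applied to the Hopf action, this gives an embedding $\Diff_0(S^1)\to\Diff_0(S^m)$ for every odd $m$. It can be chosen to preserve a great circle and to induce the standard action there (Remark \ref{section rem}). So diffeomorphisms of the circle can be extended homomorphically to $S^3$, although by Ghys' theorem \cite{Gh} they cannot be so extended to the disc.

\medskip
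\noindent\textbf{Actions on spheres.} Among manifolds with a fixed point free circle action, only the circle behaves in this way.

\begin{theorem}\label{rigid thm}
Let $M$ be a closed connected manifold of dimension $n\geq2$ that has a smooth circle action without fixed points. Let $N$ be a closed manifold of dimension $m\geq1$ with the rational homology of $S^m$. If $\rho:\Diff_0(M)\to\Diff(N)$ is a nontrivial homomorphism, then $m=n$, and there is a smooth covering map $\sigma:N\to M$ with $\sigma\circ\rho(g)=g\circ\sigma$ for all $g$.
\end{theorem}

Together, Theorems \ref{circle thm} and \ref{rigid thm} answer the third question for all odd $n$.

\begin{corollary}\label{sphere cor}
Let $n$ be odd and $m\geq1$. A nontrivial homomorphism $\Diff_0(S^n)\to\Diff(S^m)$ exists if and only if $m=n$, or $n=1$ and $m$ is odd. For $n\geq3$, every such homomorphism is conjugation by a diffeomorphism.
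\end{corollary}

Section \ref{known sec} reviews earlier work. Section \ref{flow sec} contains the main construction, which extends a suitable flow to an action of $\tG$. Theorems \ref{odd thm} and \ref{circle thm} are deduced in Section \ref{existence sec}. Theorem \ref{rigid thm} is proved in Section \ref{rigid sec}, independently of the construction.

\section{Homomorphisms between diffeomorphism groups: known results}\label{known sec}

Ghys \cite{Gh} proved that the action of $\Diff_0(S^n)$ on $S^n$ does not extend to a $C^1$ action on the ball. Herman showed that $G$ has no nontrivial $C^1$ action on the disc, and Mann \cite{Mann} generalized this to all odd-dimensional spheres and all balls. See \cite{MN} for other bounding manifolds.

We will use two general theorems. For an open set $U$, write $\Diff_c(U)$ for the group of diffeomorphisms that are isotopic to the identity by an isotopy with compact support in $U$. If $U$ is connected, this group is simple (see \cite{Ba}).

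\begin{theorem}[Hurtado \cite{Hu}]\label{hurtado thm}
If $M$ and $N$ are closed, then every homomorphism $\Diff_0(M)\to\Diff(N)$ is continuous.
\end{theorem}

Hurtado takes the target to be $\Diff_0(N)$. This makes no difference, since $\Diff_0(M)$ has no nontrivial countable quotient. The second theorem is the part of the orbit classification of Chen and Mann that we need.

\begin{theorem}[Chen--Mann {\cite[Theorem 1.3 and \S2]{CM}}]\label{CM thm}
Let $M$ be closed and connected, and let $\Diff_0(M)$ act on a manifold $N$. For each $p\in N$ there is a finite set $\sigma(p)\subset M$ such that the stabilizer of $p$ preserves $\sigma(p)$ and contains $\Diff_c(M\smallsetminus\sigma(p))$.
\end{theorem}

This describes single orbits. Chen and Mann pose the further problem of determining how orbits can fit together to form a given manifold. Hurtado \cite{Hu} classified the actions with $\dim N\leq\dim M$, and Chen and Mann showed that $N$ fibers over $M$ whenever the action is nontrivial and $\dim N<2\dim M$. For $M=S^1$ these results concern only $N=S^1$. Actions of $\Homeo_0(S^1)$ on surfaces are classified in \cite{Mi, CM}. Our theorems place no upper bound on $\dim N$.

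\boldhead{Topological and homological analogues}

Actions by \emph{homeomorphisms} are much easier to find. The group $\Homeo_0(S^n)$ acts on the join $S^n*S^n=S^{2n+1}$, so differentiability is essential in Theorem \ref{rigid thm}. The group $\Homeo_0(S^1)$ acts on the geometric realization of any cyclic set \cite{Dr}. Our construction starts from the same picture, in which a circle is cut into labelled arcs of variable length. This picture underlies the combinatorial models for circle bundles of Kontsevich \cite{Ko} and Mn\"ev \cite{Mn}. The work here lies in obtaining an action that is smooth on a prescribed manifold, and in treating flows that are not periodic.

Theorem \ref{circle thm} also has a homological precursor. Using Mather--Thurston theory, Nariman \cite{Na} proved that bundles associated to a free torus action on $N$ are cobordant to flat $N$-bundles. He deduced that all powers of the Euler class are nonzero for flat odd-dimensional sphere bundles, answering a question of Haefliger. Theorem \ref{circle thm} accounts for this nonvanishing by a homomorphism of groups; see Remark \ref{flat rem}.

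\section{Extending flows}\label{flow sec}

Let $R$ be a vector field on a closed manifold $N$. A function or set is \emph{invariant} if it is invariant under the flow of $R$. Let $\cc$ be the space of vector fields that commute with $R$, and let $\cc(p)\subset T_pN$ be the space of their values at $p$. Note that $\cc$ is a module over the smooth invariant functions, and that $Xh$ is invariant whenever $X\in\cc$ and $h$ is invariant.

\begin{definition}
The field $R$ is \emph{admissible} if there is a smooth map $f:N\to\C^d\smallsetminus\{0\}$, for some $d$, such that $Rf=2\pi i f$ and
\begin{equation}\label{span eq}
df_p(\cc(p))=df_p(T_pN)\qquad\text{for all }p\in N.
\end{equation}
\end{definition}

The purpose of this section is to prove the following.

\begin{theorem}\label{flow thm}
If $R$ is admissible, then there is an action $\rho$ of $\tG$ on $N$ in which translation by $s$ acts as the time $s$ map of $R$. Every element of $\ker\rho$ is an integer translation.
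\end{theorem}

Here is the idea. To each $p\in N$ we attach a division of $S^1$ into arcs $[x_j(p),x_j(p)+t_j(p)]$, where $\{t_j\}$ is a partition of unity on $N$. A diffeomorphism of the circle changes the lengths and positions of the arcs. We realize the change of lengths by an auxiliary action of $(0,\infty)^q$ on $N$, and then correct the positions with the flow of $R$.

\boldhead{Local angles and commuting collars}

The first lemma will determine the cyclic order of the arcs.

\begin{lemma}\label{angle lem}
The unit sphere in $\C^d$ has a finite cover by open sets $V_j$, each a union of Hopf circles, with smooth maps $\theta_j:V_j\to\R/\Z$ such that $\theta_j(e^{2\pi is}z)=\theta_j(z)+s$, and such that $\theta_i(z)\neq\theta_j(z)$ whenever $i\neq j$ and $z\in V_i\cap V_j$.
\end{lemma}

\begin{proof}
Give $\C P^{d-1}$ the metric $\min_s|z-e^{2\pi is}w|$. Let $\epsilon<1$, and choose a maximal set of points with mutual distances at least $\epsilon$. By comparing volumes, each has at most $C$ others within distance $2\epsilon$, with $C$ independent of $\epsilon$. If $\epsilon$ is small, we can choose unit vectors $v_1,\dots,v_q$ representing these points, one at a time, so that $|v_i-v_j|\geq2\epsilon$ for $i\neq j$. Indeed, on each Hopf circle we need only avoid $C$ sets of diameter at most $4\epsilon$.

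Let $V_j$ be the preimage of the open $\epsilon$-ball about $[v_j]$, and put $\theta_j(z)=\frac1{2\pi}\arg\langle z,v_j\rangle$. Then $|z-e^{2\pi i\theta_j(z)}v_j|<\epsilon$ on $V_j$. Hence $\theta_i(z)=\theta_j(z)$ implies $|v_i-v_j|<2\epsilon$, and so $i=j$.
\end{proof}

The second lemma is the usual construction of compatible collars for transverse hypersurfaces. We give the proof because it must be carried out inside $\cc$, and $R$ need not preserve a metric.

\begin{lemma}\label{collar lem}
Let $h_1,\dots,h_q$ be smooth invariant functions and let $H_j=h_j^{-1}(0)$. Suppose that, for every $p$, the forms $dh_j$ with $p\in H_j$ are linearly independent on $\cc(p)$. Then there are $Y_1,\dots,Y_q\in\cc$ such that, for all $i$ and $j$,
$$Y_jh_i=\delta_{ij}\quad\text{and}\quad[Y_i,Y_j]=0\qquad\text{near }H_i\cap H_j.$$
\end{lemma}

\begin{proof}
We first arrange the relations $Y_jh_i=\delta_{ij}$. Let $h=(h_1,\dots,h_q)$. For $c\in h(N)$ put $I_c=\{j:c_j=0\}$. By compactness there are finitely many $X_\alpha\in\cc$, and a neighborhood $O_c$ of $c$, such that the matrix
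$$Q_{il}=\sum_\alpha(X_\alpha h_i)(X_\alpha h_l),\qquad i,l\in I_c,$$
is invertible on $h^{-1}(O_c)$. Shrink $O_c$ so that the coordinates with index outside $I_c$ do not vanish on it. On $h^{-1}(O_c)$ put
$$Y_j^c=\sum_{l,\alpha}(Q^{-1})_{jl}(X_\alpha h_l)X_\alpha\quad\text{for }j\in I_c,\qquad Y_j^c=0\quad\text{otherwise}.$$
These fields commute with $R$, and $Y_j^ch_i=\delta_{ij}$ for $i,j\in I_c$. Patch them with a finite partition of unity pulled back by $h$. Near $H_i\cap H_j$ only terms with $i,j\in I_c$ contribute, so the resulting $Y_j\in\cc$ satisfy $Y_jh_i=\delta_{ij}$ there.

Next we arrange commutation for the pairs $i<j$, in the order $(1,2),(1,3),(2,3),(1,4),\dots$. At the step $(i,j)$ we change only $Y_j$. For small $\eta$, the flow of $Y_i$ identifies $\{|h_i|<\eta\}$ with $(-\eta,\eta)\times H_i$, so that $h_i=s$ and $Y_i=\del_s$. Let $Y'$ be the field on this collar that is independent of $s$ and agrees with $Y_j$ at $s=0$. It commutes with $R$, because the flow of $R$ preserves $H_i$, $Y_i$ and $Y_j$. Replace $Y_j$ by
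$$\chi(h_i)Y'+(1-\chi(h_i))Y_j,$$
where $\chi$ is supported in $(-\eta,\eta)$ and equals $1$ near $0$. The new field lies in $\cc$ and commutes with $Y_i$ near $H_i$.

We check that, for small $\eta$, the relations already established survive. Fix an index $l$, possibly equal to $i$ or $j$. Choose a product neighborhood $B=(-\eta_0,\eta_0)\times O$ of $H_i\cap H_j\cap H_l$ on which all the established relations among these three indices hold. On $B$ the function $h_l-\delta_{il}s$ is independent of $s$. Hence so is $Y'h_l$, which therefore equals $\delta_{jl}$.

If $l<i$, then on $B$ the field $Y_l$ is independent of $s$ and tangent to the level sets of $s$. So it annihilates $\chi(h_i)$, and $[Y_l,Y']$ is independent of $s$. At $s=0$ this bracket equals $[Y_l,Y_j]=0$, since $Y'-Y_j$ vanishes along $H_i$.

Thus on $B$ the new field satisfies the relations that $Y_j$ did. By compactness, $H_j\cap H_l\cap\{|h_i|\leq\eta\}\subset B$ for small $\eta$. Near the other points of $H_j\cap H_l$ nothing has changed.
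\end{proof}

\boldhead{Rescaling a partition of unity}

\begin{proposition}\label{toric prop}
Let $R$ be admissible. Then there are invariant open sets $U_1,\dots,U_q$, invariant compact sets $C_j\subset U_j$, smooth maps $\theta_j:U_j\to\R/\Z$, an invariant smooth partition of unity $t_1,\dots,t_q$, and a smooth action of $A=(0,\infty)^q$ commuting with the flow of $R$, such that
\begin{enumerate}[a)]
\item $R\theta_j=1$, and $\theta_i-\theta_j$ does not vanish on $U_i\cap U_j$ for $i\neq j$;
\item $C_j$ is preserved by $A$, and outside $C_j$ the function $t_j$ vanishes and the $j$th factor of $A$ acts trivially;
\item for $\lambda\in A$ and $p\in N$,
$$t_j(\lambda\cdot p)=\frac{\lambda_jt_j(p)}{\sum_i\lambda_it_i(p)}.$$
\end{enumerate}
Moreover, $A$ has a fixed point.
\end{proposition}

\begin{proof}
Pull back the sets $V_j$ and the maps $\theta_j$ of Lemma \ref{angle lem} by $f/|f|$. This gives $U_j$ and $\theta_j$ satisfying a). Choose smooth functions $b_j:\C P^{d-1}\to[0,1]$, supported in the images of the $V_j$, such that the sets $\{b_j=1\}$ cover. Put $h_j=b_j\circ[f]-c_j$ with $c_j\in(0,1)$. By Sard's theorem we can choose the $c_j$ so that $0$ is a regular value of $(h_j)_{j\in I}$ for every set of indices $I$. Since the $h_j$ factor through $f$, condition \eqref{span eq} shows that Lemma \ref{collar lem} applies.

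Let $Y_j$ be the fields it provides. Take $\epsilon>0$ smaller than every $c_j$ and $1-c_j$, and so small that the relations of that lemma hold near $\{|h_i|\leq\epsilon,\ |h_j|\leq\epsilon\}$ for all $i,j$. We may also assume that some point $p_*$ satisfies $|h_j(p_*)|>\epsilon$ for all $j$. On $(-\epsilon,\epsilon)$ define
$$L(y)=\sinh\Big(\frac{y}{\epsilon^2-y^2}\Big),\qquad \phi=\frac{e^L}{1+e^L},\qquad v=\frac1{L'}.$$
Extend $\phi$ by $0$ on the left and by $1$ on the right, and extend $v$ by $0$. Both are smooth on $\R$, and $v\phi'=\phi(1-\phi)$. Put
$$\phi_j=\phi(h_j),\qquad Z_j=v(h_j)Y_j,\qquad C_j=\{h_j\geq-\epsilon\}.$$
The fields $Z_j$ commute with $R$ and with each other, and
$$Z_j\phi_i=\delta_{ij}\,\phi_i(1-\phi_i).$$
They are tangent to the boundary of every $C_i$. Both $Z_j$ and $\phi_j$ vanish outside $C_j$. Let $\Phi_s$, for $s\in\R^q$, be the time one map of $\sum s_jZ_j$. Then
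$$\phi_j\circ\Phi_s=\frac{e^{s_j}\phi_j}{e^{s_j}\phi_j+1-\phi_j}.$$

We obtain the action of $A$ by reparametrizing $\Phi$. Define positive functions $\Lambda_j(\lambda,p)$ by downward induction:
$$\Lambda_{q+1}=1,\qquad \Lambda_j=\lambda_j\phi_j(p)+(1-\phi_j(p))\Lambda_{j+1}.$$
Set $s_j(\lambda,p)=\log(\lambda_j/\Lambda_{j+1}(\lambda,p))$ and $\lambda\cdot p=\Phi_{s(\lambda,p)}(p)$. Then
\begin{equation}\label{phi eq}
\phi_j(\lambda\cdot p)=\frac{\lambda_j}{\Lambda_j}\phi_j(p),\qquad 1-\phi_j(\lambda\cdot p)=\frac{\Lambda_{j+1}}{\Lambda_j}(1-\phi_j(p)).
\end{equation}
Downward induction using \eqref{phi eq} gives $\Lambda_j(\mu\lambda,p)=\Lambda_j(\mu,\lambda\cdot p)\Lambda_j(\lambda,p)$. Hence $s(\mu\lambda,p)=s(\mu,\lambda\cdot p)+s(\lambda,p)$, and we have a smooth action of $A$. It commutes with the flow of $R$, preserves each $C_j$, and fixes $p_*$. If $p\notin C_j$ and $\lambda$ lies in the $j$th factor, then all $\Lambda_i(\lambda,p)$ equal $1$. So only $s_j$ can be nonzero, and $\lambda\cdot p=p$.

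Finally, put $t_j=\phi_j\prod_{i<j}(1-\phi_i)$. At each point some $\phi_i$ equals $1$, so $\sum t_j=1$. By \eqref{phi eq}, $t_j(\lambda\cdot p)=\lambda_jt_j(p)/\Lambda_1$. Summing over $j$ gives $\Lambda_1=\sum\lambda_it_i(p)$, which proves c).
\end{proof}

\boldhead{Proof of Theorem \ref{flow thm}}

We keep the notation of Proposition \ref{toric prop}. The group $P=A\times\R$ acts on $N$, the second factor by the flow of $R$. Let $J(p)=\{j:p\in C_j\}$. The distinct points $\theta_j(p)$ give $J(p)$ a cyclic order, and we write $j^+$ for the successor of $j$. The set $J(p)$ is constant along orbits of $P$. Since $P$ is connected, so is its cyclic order.

\medskip
\noindent\emph{The arcs.} For $\theta\in\R/\Z$ let $\{\theta\}\in[0,1)$ be its representative. Define $x_j:U_j\to\R/\Z$ by
$$x_j=\theta_j+\sum_l t_l\,\{\theta_l-\theta_j\},$$
where the $l$th term is zero outside $U_l$. By a) and b), $x_j$ is smooth and $Rx_j=1$. We claim that
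\begin{equation}\label{arc eq}
x_{j^+}(p)=x_j(p)+t_j(p)\qquad\text{for }j\in J(p).
\end{equation}
If $J(p)=\{j\}$, this holds because $t_j(p)=1$. Otherwise put $i=j^+$. Since $\sum t_l=1$,
$$x_i-x_j=\sum_{l\in J(p)}t_l\big(\{\theta_i-\theta_j\}+\{\theta_l-\theta_i\}-\{\theta_l-\theta_j\}\big)\pmod 1.$$
The expression in parentheses is $1$ if $\theta_l$ lies in the arc $[\theta_j,\theta_i)$, and $0$ otherwise. The first case occurs only for $l=j$. This proves \eqref{arc eq}.

For $j\in J(p)$, let $\Delta_j(\,\cdot\,,p):P\to\R$ be the continuous lift of $\gamma\mapsto x_j(\gamma\cdot p)-x_j(p)$ that vanishes at the identity. It exists because $P$ is simply connected. Uniqueness of lifts gives
\begin{align}
\Delta_j(\gamma_1\gamma_2,p)&=\Delta_j(\gamma_1,\gamma_2\cdot p)+\Delta_j(\gamma_2,p),\label{d1}\\
\Delta_j((\lambda,s),p)&=\Delta_j((\lambda,0),p)+s,\label{d2}\\
\Delta_{j^+}(\gamma,p)-\Delta_j(\gamma,p)&=t_j(\gamma\cdot p)-t_j(p).\label{d3}
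\end{align}

\noindent\emph{Definition of the action.} Let $g\in\tG$. Both $g'$ and the displacement $D_g(x)=g(x)-x$ are functions on $\R/\Z$. Given $p\in N$, write $x_j,t_j$ for their values at $p$, and define $\lambda=\lambda(g,p)\in A$ by
\begin{equation}\label{lambda eq}
\lambda_j=\int_0^1g'(x_j+ut_j)\,du\quad\text{for }j\in J(p),\qquad\lambda_j=1\quad\text{otherwise}.
\end{equation}
By \eqref{arc eq}, for $j\in J(p)$ we have
\begin{equation}\label{length eq}
\lambda_jt_j-t_j=D_g(x_{j^+})-D_g(x_j).
\end{equation}
Summing over $J(p)$ gives $\sum\lambda_jt_j=1$. So c) gives $t_j(\lambda\cdot p)=\lambda_jt_j$. It now follows from \eqref{d3} and \eqref{length eq} that the number
$$\tau=D_g(x_j)-\Delta_j((\lambda,0),p)$$
is independent of $j\in J(p)$. Put
$$\gamma(g,p)=(\lambda,\tau)\in P,\qquad\rho(g)p=\gamma(g,p)\cdot p.$$
By \eqref{d2}, $\gamma(g,p)$ is the unique element of $P$ that has first component \eqref{lambda eq} and satisfies
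\begin{equation}\label{char eq}
\Delta_j(\gamma(g,p),p)=D_g(x_j)\qquad\text{for }j\in J(p).
\end{equation}
In particular,
\begin{equation}\label{equiv eq}
x_j(\rho(g)p)=g(x_j),\qquad t_j(\rho(g)p)=g(x_j+t_j)-g(x_j).
\end{equation}
If $g$ is translation by $s$, then $\gamma(g,p)=(1,s)$, so $\rho(g)$ is the time $s$ map of $R$.

\medskip
\noindent\emph{The group law.} Let $g_1,g_2\in\tG$ and $p'=\rho(g_2)p$. Then $J(p')=J(p)$. For $j\in J(p)$, the number $\lambda_j(g,p)$ is a difference quotient of $g$ if $t_j>0$, and is $g'(x_j)$ if $t_j=0$. In both cases \eqref{equiv eq} gives
$$\lambda_j(g_1g_2,p)=\lambda_j(g_1,p')\,\lambda_j(g_2,p).$$
By \eqref{d1}, \eqref{char eq} and \eqref{equiv eq},
$$\Delta_j\big(\gamma(g_1,p')\gamma(g_2,p),p\big)=D_{g_1}(g_2(x_j))+D_{g_2}(x_j)=D_{g_1g_2}(x_j).$$
Uniqueness gives $\gamma(g_1g_2,p)=\gamma(g_1,p')\gamma(g_2,p)$. Hence $\rho(g_1g_2)=\rho(g_1)\rho(g_2)$.

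\medskip
\noindent\emph{Smoothness.} The set $J(p)$ jumps as $p$ varies, so this needs an argument. Fix $p_0$ and an index $j_0$ with $t_{j_0}(p_0)>0$. Choose a neighborhood $O$ of $p_0$, contained in $U_j$ for every $j\in J(p_0)$, on which $t_{j_0}>0$ and $J(p)\subset J(p_0)$. For $p\in O$, define $\hat\lambda(g,p)$ by \eqref{lambda eq} with $J(p_0)$ in place of $J(p)$. This is a smooth function of $p$.

The elements $\hat\lambda$ and $\lambda$ differ only in factors of $A$ with index outside $J(p)$. By b), these factors fix the $P$-orbit of $p$ pointwise. So on $O$ we have
$$\rho(g)p=\Big(\hat\lambda,\ D_g(x_{j_0}(p))-\Delta_{j_0}((\hat\lambda,0),p)\Big)\cdot p.$$
The function $\Delta_{j_0}$ is smooth on $P\times\{t_{j_0}>0\}$. Thus $\rho(g)$ is smooth, and it depends continuously on $g$ in the $C^\infty$ topology. Its inverse is $\rho(g^{-1})$.

Finally, suppose that $\rho(g)$ is the identity. Along a flow line in $C_j$, the map $x_j$ takes every value in $\R/\Z$. By \eqref{equiv eq}, $g$ induces the identity on $\R/\Z$, so it is an integer translation. \qed

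\begin{remark}\label{section rem}
Let $s\mapsto p_s$ be a flow line of $R$ consisting of fixed points of $A$, parametrized so that $x_j(p_s)=s$ for some $j\in J(p_0)$. Along it $\tau=D_g(s)$, and so $\rho(g)p_s=p_{g(s)}$. If $R$ generates a free action of $\R/\Z$, this orbit is an embedded circle on which $G$ acts in the standard way.
\end{remark}

\section{Circle actions and open books}\label{existence sec}

We begin with the obstruction, which is an infinitesimal counterpart of the finite order arguments of Herman and Mann.

\begin{proposition}\label{no zero prop}
Let $\tG^r$ act on a closed connected manifold $N$, with each factor acting nontrivially. Let $R_1,\dots,R_r$ generate the translation flows of the factors. Then $R_1,\dots,R_r$ are linearly independent at every point. In particular, $\chi(N)=0$.
\end{proposition}

\begin{proof}
For each $l\geq1$, the fields $\del_x$, $\cos(2\pi lx)\del_x$ and $\sin(2\pi lx)\del_x$ integrate to a continuous homomorphism $\widetilde{\SL}(2,\R)\to\tG$. A continuous action of a Lie group by smooth diffeomorphisms is smooth \cite[Chapter V]{MZ}. So the first factor gives smooth complex vector fields $E_l$ on $N$, commuting with $R_2,\dots,R_r$, such that
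\begin{equation}\label{sl2 eq}
[R_1,E_l]=2\pi il\,E_l,\qquad[E_l,\overline{E_l}]=\kappa_lR_1,\qquad\kappa_l\neq0.
\end{equation}

Suppose that a nontrivial combination $X=\sum c_\alpha R_\alpha$ vanishes at $p$. After renumbering and scaling, $c_1=1$. Then $[X,E_l]=2\pi il\,E_l$. Since $X(p)=0$, bracketing with $X$ is a linear operator on the finite-dimensional space of $1$-jets of vector fields at $p$. It has finitely many eigenvalues, so the $1$-jet of $E_l$ at $p$ vanishes for large $l$. Fix such an $l$. By \eqref{sl2 eq}, the $1$-jet of $R_1$ vanishes at $p$ as well. In coordinates near $p$, the relations \eqref{sl2 eq} give
$$|R_1|+|E_l|\leq C\big(|DR_1|+|DE_l|\big)\big(|R_1|+|E_l|\big).$$
As $DR_1$ and $DE_l$ vanish at $p$, it follows that $R_1=0$ near $p$.

The same argument applies with $X=R_1$ at any zero of $R_1$. So the zero set of $R_1$ is nonempty, open and closed, and $R_1=0$. The kernel of the action of the first factor therefore contains all translations. Since $G$ is simple, this kernel is $\tG$, a contradiction.
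\end{proof}

\boldhead{Proof of Theorem \ref{circle thm}}

Part b) follows from Proposition \ref{no zero prop}.

For a), first let $r=1$, and let $R$ generate the action of $T=\R/k\Z$. Every stabilizer lies in $\Z/k\Z$, so $s\cdot p\mapsto e^{2\pi is}$ is a well-defined function on the orbit of any point $p$. Extend it to a smooth function $F$ on $N$. The function
$$p'\longmapsto\frac1k\int_0^ke^{-2\pi is}F(s\cdot p')\,ds$$
is an eigenfunction of $R$ with eigenvalue $2\pi i$, and it equals $1$ at $p$. Finitely many such functions give a map $f:N\to\C^d\smallsetminus\{0\}$ with $Rf=2\pi if$.

Given $w\in T_pN$, let $\bar w$ be its average under the stabilizer of $p$. This stabilizer preserves $f$, so $df(\bar w)=df(w)$. The vector $\bar w$ extends to a $T$-invariant field along the orbit of $p$, and then, by averaging, to a $T$-invariant field on $N$. This proves \eqref{span eq}. Theorem \ref{flow thm} now gives an action of $\tG$. Translation by $k$ acts trivially, so the action descends to $G^{(k)}$.

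For general $r$, let $R_1,\dots,R_r$ generate the action of $T=(\R/k\Z)^r$. We carry out the construction for all factors at once. Let ``invariant'' mean $T$-invariant, and let $\cc$ be the space of $T$-invariant fields. The argument above gives nowhere zero maps $f^1,\dots,f^r$ with $R_\beta f^\alpha=2\pi i\delta_{\alpha\beta}f^\alpha$, such that $(f^1,\dots,f^r)$ satisfies \eqref{span eq}.

Each $f^\alpha$ gives a family of functions $h^\alpha_j$ as in Proposition \ref{toric prop}. Apply Sard's theorem and Lemma \ref{collar lem}, whose proof is unchanged, to the union of these families. Then all the fields $Z^\alpha_j$ commute. Each family defines an action of a group $A^\alpha$, together with functions $t^\alpha_j$ and $x^\alpha_j$. For $\beta\neq\alpha$, the group $A^\beta$ preserves $\phi^\alpha_j$, $t^\alpha_j$ and $C^\alpha_j$, and hence commutes with $A^\alpha$.

Let $P=\prod A^\alpha\times\R^r$, and define $\Delta^\alpha_j$ on all of $P$ using $x^\alpha_j$. Then \eqref{d1}--\eqref{d3} hold, with $s_\alpha$ on the right side of \eqref{d2}. For $(g_1,\dots,g_r)\in\tG^r$, define $\lambda=(\lambda^1,\dots,\lambda^r)$ by using $g_\alpha$ in \eqref{lambda eq} for $\lambda^\alpha$, and put $\tau_\alpha=D_{g_\alpha}(x_j^\alpha)-\Delta^\alpha_j((\lambda,0),p)$. The proofs of the group law and of smoothness apply word for word to $p\mapsto(\lambda,\tau)\cdot p$. \qed

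\begin{remark}\label{flat rem}
Let $S^1$ act freely on $N$. The inclusion $S^1\to G$ is a homotopy equivalence. Morita \cite{Mo} proved that $H^*(BG;\Q)\to H^*(BG^\delta;\Q)$ is injective, where $\delta$ denotes the discrete topology. So by Theorem \ref{circle thm}, a class in $H^*(B\Diff_0(N);\Q)$ that is nonzero on $BS^1$ is also nonzero on $B\Diff_0(N)^\delta$. For the Hopf action this recovers the nonvanishing theorem of Nariman \cite{Na}, and shows that the classes are detected on a subgroup isomorphic to $\Diff_0(S^1)$.
\end{remark}

\boldhead{Open books}

An \emph{open book} on a closed manifold $N$ consists of a closed codimension two submanifold $B$, called the binding, a neighborhood $B\times\{z\in\C:|z|<4\}$ of $B$, and a fibration $\psi:N\smallsetminus B\to\R/\Z$ that equals $\frac1{2\pi}\arg z$ on this neighborhood. The binding may be empty or disconnected.

\begin{theorem}[Alexander \cite{Al}, Quinn \cite{Qu}]\label{book thm}
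Every closed orientable manifold of odd dimension at least $3$ has an open book.
\end{theorem}

Open books are a classical tool for building foliations of codimension one \cite{La}. They serve us in a similar way.

\begin{lemma}\label{book lem}
Suppose that $\dim N\geq2$ and that $N$ has an open book whose binding is empty or has an admissible vector field. Then $N$ has an admissible vector field whose time $l$ map is not the identity for any integer $l\neq0$.
\end{lemma}

\begin{proof}
Suppose first that $B$ is nonempty. Let $R_B$ be an admissible field on $B$, with associated map $f_B$. Choose a field $S$ on $N$ that satisfies $S\psi=1$ off $B$ and generates the rotation $(b,z)\mapsto(b,e^{2\pi is}z)$ on $B\times\{|z|\leq3\}$. Choose smooth functions $\alpha,\beta,\mu$ of $|z|$ such that
\begin{itemize}
\item $\alpha=1$ near $0$, and $\alpha=0$ for $|z|\geq1$;
\item $\beta=1$ for $|z|\leq2$, and $\beta=0$ for $|z|\geq3$;
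\item $\mu=|z|$ near $0$, $\mu>0$ for $z\neq0$, and $\mu=1$ for $|z|\geq1$.
\end{itemize}
Extend them by constants to $N$, and put
$$R=S+\beta R_B,\qquad f=(\alpha f_B,\ \mu e^{2\pi i\psi}).$$
Near $B$ we have $f=(f_B,z)$. Thus $f$ is smooth and nowhere zero, and $Rf=2\pi if$.

We check \eqref{span eq}. Outside $B\times\{|z|\leq1\}$ we have $f=(0,e^{2\pi i\psi})$, so the image of $df$ is spanned by $df(R)$. On $B\times\{|z|<2\}$ the flow of $R$ is the product of the flow of $R_B$ with the rotation. Two kinds of fields commute with it:
\begin{enumerate}[i)]
\item fields on $B$ that commute with $R_B$;
\item the fields $(0,w(b))\in T_bB\oplus\C$, where $w$ is a complex multiple of a component of $f_B$.
\end{enumerate}
After multiplication by a cutoff function of $|z|$, they belong to $\cc$. The fields of the second kind span the $\C$ direction at every point, since $f_B$ has no zeros. The images under $df$ of the fields of the first kind span $df(T_bB)$, since $R_B$ is admissible. So $R$ is admissible.

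On a level set of $|z|$ where $\beta$ is irrational, the time $l$ map multiplies $f_B$ by $e^{2\pi il\beta}\neq1$. Hence it is not the identity.

If $B$ is empty, then any $R$ with $R\psi=1$ is admissible, with $f=e^{2\pi i\psi}$. By changing $R$ we can compose the return map of a fiber with any diffeomorphism isotopic to the identity. So we may assume that the return map has infinite order: if it has finite order, compose it with a local dilation at one point.
\end{proof}

\boldhead{Proof of Theorem \ref{odd thm}}

On a finite union of circles, the field $\del_x$ is admissible, with $f=e^{2\pi ix}$. The binding of an open book on an orientable manifold is orientable, because its normal bundle is trivial. So Theorem \ref{book thm} and Lemma \ref{book lem} show, by induction, that every closed orientable manifold of odd dimension has an admissible field $R$. In dimension at least $3$, we can take $R$ to have no nonzero integer period. The action given by Theorem \ref{flow thm} is then faithful. It has no global fixed point, since $R$ has no zeros. \qed

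\section{(Non-existence of) actions on spheres}\label{rigid sec}

We turn to Theorem \ref{rigid thm}. The plan is to map $N$ equivariantly to a space of finite subsets of $M$, and then to apply a Borsuk--Ulam argument to the circle action.

Let $M$ and $N$ be closed connected manifolds of dimensions $n$ and $m$, and let $\rho:\Diff_0(M)\to\Diff(N)$ be a nontrivial homomorphism. By Theorem \ref{hurtado thm} it is continuous. The set $\sigma(p)$ of Theorem \ref{CM thm} is the union of the finite orbits in $M$ of the stabilizer of $p$. Hence it is unique, and
$$\sigma(\rho(g)p)=g(\sigma(p)).$$
Let $k=|\sigma(p)|$. Composing $kn$ flows gives a family $g_u\in\Diff_0(M)$, with $u$ in a small open ball in $\R^{kn}$, such that $u\mapsto g_u(\sigma(p))$ is a chart of the configuration space of $k$ points. Then $u\mapsto\rho(g_u)p$ is continuous and injective. By invariance of domain,
\begin{equation}\label{dim eq}
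n\,|\sigma(p)|\leq m.
\end{equation}

The next lemma is where differentiability enters; it fails for the action on a join. It strengthens the result of Chen and Mann \cite{CM} that there are no global fixed points. The estimate in the proof is that of Thurston's stability theorem \cite{Th}.

\begin{lemma}\label{support lem}
The set $\sigma(p)$ is nonempty for every $p$, and it depends continuously on $p$ in the Hausdorff metric.
\end{lemma}

\begin{proof}
Let $p_i\to p$. By \eqref{dim eq}, after passing to a subsequence, the sets $\sigma(p_i)$ converge to a finite set $F$. (We put $F=\emptyset$ if they are all empty.) It suffices to show that $F=\sigma(p)$. Indeed, the set where $\sigma=\emptyset$ is then open and closed, and it is not all of $N$ because $\rho$ is nontrivial.

Suppose that $x\in\sigma(p)\smallsetminus F$. Take a diffeomorphism in $\Diff_c(M\smallsetminus F)$ that moves $x$ off $\sigma(p)$. It fixes $p_i$ for large $i$, so it fixes $p$. This is impossible, since it does not preserve $\sigma(p)$.

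Now suppose that $x\in F\smallsetminus\sigma(p)$. Choose a chart $U\cong\R^n$, with $x=0$, that misses $\sigma(p)$ and meets $F$ only at $x$. The group $\Diff_c(U)$ fixes $p$, and taking derivatives at $p$ gives a homomorphism $\Diff_c(U)\to\GL(m,\R)$. This is not injective. Indeed, $\Diff_c(U)$ contains direct products of arbitrarily many nonabelian groups, and their images would give arbitrarily long strictly decreasing chains of centralizers in the algebra of $m\times m$ matrices. By simplicity, the homomorphism is trivial.

Let $y$ be the first coordinate on $U$. Cut off the fields $\del_y$, $-y^2\del_y$ and $y\del_y$ outside a large ball. Their flows give elements $a_t,b_t,c_s$ of $\Diff_c(U)$ which, along the trajectories used below, change only $y$, by
$$a_t(y)=y+t,\qquad b_t(y)=\frac{y}{1+ty},\qquad c_s(y)=sy.$$
For $0\leq t\leq1$ and $d=1+t^2$, the identities
$$c_4a_tc_4^{-1}=a_{4t},\qquad c_4^{-1}b_tc_4=b_{4t},\qquad a_tb_t=b_{t/d}\,c_{d^2}\,a_{t/d}$$
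hold on a fixed neighborhood of $0$. Put $a=a_{1/2}$, $b=b_{1/2}$ and $c=c_4$. Letting $t$ decrease to $0$, we see that the three words
\begin{equation}\label{words eq}
a^{-4}cac^{-1},\qquad b^{-4}c^{-1}bc,\qquad(bca)^{-1}a^2b^2
\end{equation}
lie in $\Diff_c(U\smallsetminus\{x\})$. So they fix $p_i$ for large $i$.

In a chart at $p$, put $v_i(g)=\rho(g)p_i-p_i$ and $\nu_i=\max\{|v_i(a)|,|v_i(b)|,|v_i(c)|\}$. For each $g\in\Diff_c(U)$, the Lipschitz constant of $\rho(g)-\mathrm{id}$ on a ball about $p$ tends to $0$ with the radius. Hence, for fixed $g_1,g_2\in\Diff_c(U)$,
$$v_i(g_1g_2)=v_i(g_1)+v_i(g_2)+o(|v_i(g_2)|).$$
It follows that $v_i$ is additive on any fixed word in $a^{\pm1},b^{\pm1},c^{\pm1}$, up to an error $o(\nu_i)$. The words \eqref{words eq} give
$$3v_i(a)=o(\nu_i),\qquad3v_i(b)=o(\nu_i),\qquad v_i(a)+v_i(b)-v_i(c)=o(\nu_i).$$
So $\nu_i=0$ for large $i$. Then $a$ fixes $p_i$, so it preserves $\sigma(p_i)$, and in the limit it preserves $F$. But $a$ moves $x$ to another point of $U$. This contradiction proves the lemma.
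\end{proof}

\boldhead{Proof of Theorem \ref{rigid thm}}

Let $T$ be a circle acting on $M$ without fixed points. Let $X_k$ be the space of nonempty subsets of $M$ with at most $k$ points, where $k=\max_p|\sigma(p)|$. By Lemma \ref{support lem}, $\sigma:N\to X_k$ is a continuous $T$-equivariant map. Since $T$ is connected, it preserves no nonempty finite subset of $M$. So it has no fixed points in $X_k$ or in $N$. In particular $\chi(N)=0$, and $m$ is odd.

We use \v Cech cohomology with rational coefficients. Let $e\in H^2(BT)$ be a generator. For a compact $T$-space $Y$ there is the Gysin sequence
$$H^i(Y)\longrightarrow H_T^{i-1}(Y)\overset{e}{\longrightarrow}H_T^{i+1}(Y).$$
Since $H^i(N)=0$ for $0<i<m$, it shows that $e^{(m-1)/2}\neq0$ in $H^{m-1}_T(N)$. This class is pulled back by $\sigma$, so $H_T^{m-1}(X_k)\neq0$.

On the other hand, $e$ is nilpotent in $H_T^*(X_k)$. Indeed, by the slice theorem $X_k$ is covered by finitely many invariant open sets, each mapping equivariantly to an orbit with finite stabilizer, and $e$ vanishes on such a set. So multiplication by $e$ fails to be injective in some degree $\geq m-1$. By the Gysin sequence,
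$$H^i(X_k)\neq0\qquad\text{for some }i\geq m.$$

The space $X_j\smallsetminus X_{j-1}$ is the unordered configuration space of $j$ points in $M$, a manifold of dimension $jn$. Hence $X_j$ has no cohomology above degree $jn$. Together with \eqref{dim eq}, this forces
$$m=kn\qquad\text{and}\qquad H^{kn}(X_k)\neq0.$$
In particular $n$ is odd, so $n\geq3$.

Suppose that $k\geq2$. The manifold $X_k\smallsetminus X_{k-1}$ is connected. It is not orientable, because a loop exchanging two points inside a ball permutes two blocks of $n$ coordinates, and $n$ is odd. So both outer terms vanish in the exact sequence
$$H^{kn}_c(X_k\smallsetminus X_{k-1})\longrightarrow H^{kn}(X_k)\longrightarrow H^{kn}(X_{k-1}).$$
This is a contradiction. Therefore $k=1$ and $m=n$.

Thus $\sigma$ is a continuous equivariant map $N\to M$. By invariance of domain, the maps $u\mapsto\rho(g_u)p$ used for \eqref{dim eq} are open embeddings. So all orbits are open, the action is transitive, and $\sigma$ is a local homeomorphism. As $N$ is compact, $\sigma$ is a covering map. Its local inverses $g_u(\sigma(p))\mapsto\rho(g_u)p$ are smooth, because $\rho$ takes flows to smooth flows \cite{MZ}. By equivariance and transitivity they have constant rank. Being injective, they are local diffeomorphisms. So $\sigma$ is a smooth covering. \qed

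\begin{proof}[Proof of Corollary \ref{sphere cor}]
For $n=1$, apply Theorems \ref{hurtado thm} and \ref{circle thm}: odd-dimensional spheres have free circle actions, and every circle action on an even-dimensional sphere has a fixed point. For odd $n\geq3$, Theorem \ref{rigid thm} applies, and a smooth covering of $S^n$ by a connected manifold is a diffeomorphism.
\end{proof}

\begin{remark}
The finite covers in Theorem \ref{circle thm} a) are needed. If $G$ acts nontrivially on $N$ and a rotation of order $l$ fixes $p$, then $\sigma(p)$ has at least $l$ points. So $l\leq\dim N$ by \eqref{dim eq}.
\end{remark}

The proof of Theorem \ref{rigid thm} needs a circle action without fixed points, so it gives no information about $\Diff_0(S^{2n})$. Even dimensions also leave a gap in Theorem \ref{odd thm}. By Proposition \ref{no zero prop}, the condition $\chi(N)=0$ is necessary. Theorem \ref{flow thm} supplies actions on all manifolds that fiber over the circle, and on all open books whose binding has an admissible field.

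\begin{problem}
Which closed even-dimensional manifolds admit a nontrivial action of $\tG$? Must the signature of such a manifold vanish, if it is connected and oriented?
\end{problem}

\end{document}
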